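\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Pone}{\mathbf{P}^{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}

\title{Sections of rationally connected fibrations over real closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

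\begin{document}
\begin{abstract}
We prove that every smooth proper geometrically rationally connected variety
over a nonreal field of transcendence degree one over a real closed field has
a rational point. This case of the Manin--Koll\'ar conjecture was known when
the real closed field is \(\R\). The extension gives a uniform degree bound
for sections in every algebraic family of rationally connected fibrations
over real curves without real points. The proof solves an extremal problem in
a Hardy space for sections of the cone over a terminal Fano fibration.
We deduce answers, over all real closed fields, to Koll\'ar's question on
curves of genus zero and to a question of Benoist and Wittenberg on the real
integral Hodge conjecture.
\end{abstract}
\maketitle

\section{Introduction}

Lang conjectured that a nonreal function field in one variable over a real
closed field is \(C_1\) \cite[p.~379]{Lang}. The Manin--Koll\'ar conjecture
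then predicts a rational point on every rationally connected variety over
such a field \cite[Introduction]{Benoist}. Wu proved both statements for the
real closed field \(\R\), as consequences of tight approximation
\cite[Theorem~1 and \S7.1]{Wu}. We remove the restriction on the real closed
field.

\begin{theorem}\label{thm:main}
Let \(R\) be a real closed field, and let \(F\) be a nonreal field of
transcendence degree one over \(R\). Every smooth proper geometrically
rationally connected variety over \(F\) has an \(F\)-point.
\end{theorem}

A field is nonreal if \(-1\) is a sum of squares in it. The main example is
\(F=R(B)\) for a smooth projective curve \(B\) with \(B(R)=\varnothing\).
Tarski's principle does not derive the theorem from the case \(R=\R\), since
the existence of a section becomes a first-order statement only when its
degree is bounded. Other consequences of tight approximation are in fact false
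over non-archimedean fields \cite[Example~9.7]{BWII}. The content of
Theorem~\ref{thm:main} over \(\R\) is the following uniformity.

\begin{theorem}\label{thm:uniform}
Let \(T\) be a scheme of finite type over \(\R\), let \(\cB\to T\) be a smooth
projective family of geometrically connected curves, and let \(\cX\to\cB\) be
projective. Fix a line bundle \(H\) on \(\cX\) that is ample over \(T\). There
is an integer \(D\) with the following property. If \(t\in T(\R)\) satisfies
\(\cB_t(\R)=\varnothing\) and the generic fiber of \(\cX_t\to\cB_t\) is smooth
and geometrically rationally connected, then \(\cX_t\to\cB_t\) has a real
section of \(H\)-degree at most \(D\).
\end{theorem}

The minimal model program reduces Theorem~\ref{thm:main} to terminal Fano
varieties, for which we prove a degree bound over \(\R\)
(Proposition~\ref{prop:bound}). We delete small disks about the bad values and
construct an equivariant holomorphic section over the remaining surface, with
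values in the smooth locus. Its growth is not controlled. We then minimize a
functional on sections of the affine cone. The second variation and the
Beurling--Lax theorem bound the growth of a minimizer, and the minimizers
converge to an algebraic section as the disks shrink. The main difficulty is
that a minimizer can meet the singular locus, where it loses deformations. Our
functional rewards those intersections with a fixed divisor which occur at
smooth points. This term bounds the loss and contributes nothing to the
second variation.

When \(F\) contains \(\sqrt{-1}\), Theorem~\ref{thm:main} is due to Graber,
Harris and Starr \cite{GHS}. Homogeneous spaces of connected linear groups are
covered by Steinberg's theorem, and Benoist treated quartic del Pezzo surfaces
for \(R=\R\) \cite{Benoist}. Beraldo recently proved Lang's conjecture over
\(\R\) in every transcendence degree \cite{Beraldo}. His degree bound is
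explicit, so it transfers to all real closed fields and gives
Theorem~\ref{thm:main} for Fano complete intersections. His argument uses the
number and degrees of the defining equations, and does not apply to a general
rationally connected variety. The sections constructed in \cite{Wu} have
degree bounds that depend on the individual fibration, and the bounds of
\cite[\S12.1]{Wu} are local in the parameter.

Sections~\ref{sec:data}--\ref{sec:limit} prove Theorem~\ref{thm:main}. They use
one recent result, the existence of very free curves in the smooth locus of a
klt Fano variety, due to Xu \cite{Xu} and to Chen and Tseng \cite{CT}.
Section~\ref{sec:uniform} proves Theorem~\ref{thm:uniform} and shows that both
theorems fail for curves with real points, even when a continuous section
exists over the real locus. Section~\ref{sec:apps} answers Koll\'ar's question
over every real closed field, as well as \cite[Question~9.11]{BWII}.
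Our results concern existence. We do not prove weak approximation over
non-archimedean real closed fields, and the integer in
Theorem~\ref{thm:uniform} is not effective.

\section{Cones over Fano fibrations}\label{sec:data}

Fano varieties are assumed geometrically integral. A morphism from \(\Pone\) to
a smooth variety is very free if the pulled-back tangent bundle is ample. A
\emph{real Fano datum} consists of the following objects.

\begin{enumerate}
\item[(a)] A smooth \(\R\)-algebra \(\cA\) of dimension one, an element
\(q\in\cA\), a basis \(b_1,\ldots,b_e\) of \(\cA\) over \(\R[q]\), and elements
\(\gamma_0=1,\gamma_1,\ldots,\gamma_p\) of \(\cA\) with
\(\sum_i\gamma_i^2=0\). Write \(\Sigma\) for the Riemann surface of complex
points and \(\sigma\) for its conjugation, which has no fixed point. We require
\(q\colon\Sigma\to\C\) to be unramified over zero, and put \(Z=q^{-1}(0)\).

\item[(b)] A flat closed subscheme \(\cX\subset\mathbf P^{N-1}_{\cA}\) whose
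fibers \(X_z\), \(z\in\Sigma\), are terminal Fano varieties of dimension
\(n\geq1\). Let \(\cX^\circ\) be the relative smooth locus,
\(V\subset\mathbf A^N_{\cA}\) the affine cone, and \(V^\circ\) the punctured cone
over \(\cX^\circ\). Put \(m=n+1\). We are given a finite tuple \(g=(g_k)\) of
polynomials with zero set \(V\setminus V^\circ\) on \(V\), and a nowhere
vanishing section \(\varpi\) of \(\omega_{V^\circ/\cA}^{\otimes r}\) which is
homogeneous of weight one.

\item[(c)] Finitely many polynomial vector fields \(\xi_j\) along the fibers of
\(\mathbf A^N_{\cA}\), which preserve the ideal of \(V\) and span
\(T_{V^\circ/\cA}\). We are also given a homogeneous polynomial \(h\) of degree
\(\ell\) that vanishes on \(V\setminus V^\circ\) and satisfies
\[
 h=\varpi\bigl((\xi_1\wedge\cdots\wedge\xi_m)^{\otimes r}\bigr)
 \quad\text{on }V^\circ .
\]

\item[(d)] An open set \(U\subset\cX\setminus\{h=0\}\) with an \'etale morphism
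\(\varphi\colon U\to\mathbf A^n_{\cA}\). We require \(U(\C)\to\Sigma\) to be a
smooth fiber bundle with nonempty connected fibers, and every point of
\(U(\C)\) to lie on a very free curve in the smooth locus of its fiber.
\end{enumerate}

All polynomials here have coefficients in \(\cA\). The datum has
\emph{complexity at most \(d\)} if three conditions hold. The integers
\(e,p,N,r,\ell\) and the degrees of the \(\xi_j\) are at most \(d\). The functions
\(b_j,\gamma_i\) and the coefficients of \(h,\xi_1,\ldots,\xi_m\) are
\(O(|q|^d)\) at infinity. Finally, each \(V_z\) contains a point \(x\) with
\(|x|+|h(x)|^{-1}=O(|q(z)|^d)\). The constants implied here are unrestricted.

\begin{proposition}\label{prop:bound}
For every \(d\) there is an integer \(D\) such that each real Fano datum of
complexity at most \(d\) admits a nonzero point \(\sum_jy_j(q)b_j\in V(\cA)\)
with \(y_j\in\R[q]^N\) of degree at most \(D\).
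\end{proposition}

Fix a datum of complexity at most \(d\). The letter \(c\) denotes positive
constants depending only on \(d\). The letter \(C\) denotes positive constants
that may depend on the datum but not on the radius \(\rho\). We take \(\rho\)
sufficiently large in terms of the datum, so a factor \(C\) can be absorbed in
\(\rho^c\). Put
\[
 \Omega=\{z\in\Sigma:|q(z)|<\rho\},\qquad G(z)=\log\frac{\rho}{|q(z)|},
\]
and let \(\mu\) be the pullback to \(\partial\Omega\) of the normalized Haar
measure on the circle \(|w|=\rho\).

A holomorphic map \(y\colon\Omega\to\C^N\) is uniquely of the form
\(\sum_jy_j(q)b_j\), with \(y_j\) holomorphic on \(|w|<\rho\). Let \(\cH\) be the
Hilbert space of maps whose coefficient vector \(\widehat y=(y_j)\) is in the
Hardy space \(H^2\) of this disk. The squared norm \(\|y\|^2\) is the mean of
\(|\widehat y|^2\) on the circle. The involution
\(y\mapsto\overline{y\circ\sigma}\) conjugates the Taylor coefficients of
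\(\widehat y\). We call its fixed elements real.

The matrix \(\mathbf b(w)=(b_j(z))\), with rows indexed by \(z\in q^{-1}(w)\),
converts \(\widehat y(w)\) into the values of \(y\). The square of its
determinant is a polynomial in \(w\) that is nonzero at the origin. Hence
\(\mathbf b\) and \(\mathbf b^{-1}\) have norm at most \(\rho^c\) on the circle.
It follows that bounded holomorphic maps lie in \(\cH\) and that multiplication
by \(\gamma_i\) has norm at most \(\rho^c\). We also have \(|y(z)|\leq C\|y\|\)
for \(z\in Z\).

Suppose that \(y\in\cH\) and that \(h(y)\) has no zero on \(Z\). The norm of
\(h(y)\) under \(q\) is a polynomial in \(w\) and \(\widehat y\), so it belongs to
a Hardy space of positive exponent. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
 \sum_{z\in Z}\log|h(y(z))|+\sum_{h(y(a))=0}G(a)
 \leq\int\log|h(y)|\,d\mu .
\end{equation}
Sums over zeros always include multiplicities. Equality holds if \(y\) is
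holomorphic near \(\overline\Omega\). If \(\|y\|\leq\rho\), the right side is at
most \(c\log\rho\), by concavity of the logarithm.

\begin{lemma}[Beurling--Lax]\label{lem:lax}
Let \(\cM\subset\cH\) be a closed subspace stable under multiplication by \(q\).
Let \(v_1,\ldots,v_k\in\cM\), and suppose that for general \(w\) the vectors
\(\widehat v_i(w)\) form a basis of \(\{\widehat v(w):v\in\cM\}\). There is an
orthonormal family \(\Theta_1,\ldots,\Theta_k\) in \(\cM\) such that every
element of \(\cM\) is a linear combination of the \(\Theta_i\) with coefficients
in \(H^2\). The matrix \(\Pi\) defined by \((v_i)=(\Theta_i)\Pi\) satisfies
\(|\det\Pi|=|\widehat v_1\wedge\cdots\wedge\widehat v_k|\) almost everywhere on
the circle.
\end{lemma}

\begin{proof}
By \cite{Lax,Halmos}, \(\cM=\Theta\cdot(H^2)^{k'}\) for a bounded holomorphic
matrix \(\Theta\) whose boundary values are isometries almost everywhere. This
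matrix has rank \(k'\) at a general point of the disk, so \(k'=k\). Take its
columns.
\end{proof}

\section{An initial section in the smooth locus}\label{sec:start}

The next lemma is an application of the disk replacement of Gournay
\cite{Gournay} and Du, Guo and Xie \cite{DGXoka}, with the conjugate choices of
\cite[\S3]{Wu}. On a bordered surface the construction is short, and we give it
in full.

\begin{lemma}\label{lem:start}
There is an equivariant holomorphic section \(s\) of \(\cX^\circ\) near
\(\overline\Omega\) such that \(h(s)\) has no zero on \(Z\cup\partial\Omega\) and
\begin{equation}\label{eq:proximity}
 \int\log\frac{|s|^\ell}{|h(s)|}\,d\mu\leq c\log\rho .
\end{equation}
The quotient is computed with any lift to the cone.
\end{lemma}

\begin{proof}
\emph{A smooth section.}
The bundle \(U(\C)/\sigma\to\Sigma/\sigma\) has connected fibers, and its base
has the homotopy type of a graph. Thus \(U\) has a smooth equivariant section
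\(s_0\). By the complexity bound and the density of \(U_z\) in \(X_z\), each point
of \(\partial\Omega\) lies in an arc carrying a section of \(U\) on which
\(|x|^\ell/|h(x)|\leq\rho^c\). Cut \(\partial\Omega/\sigma\) into finitely many
such arcs. Over each of them choose a homotopy from \(s_0\) to the local
section, and perform it except on two short end intervals. The values on these
intervals remain in a fixed compact subset of \(U(\C)\). If the intervals are
short enough, the modified \(s_0\) satisfies \eqref{eq:proximity}.

Put \(\Sigma'=\{|q|\leq2\rho\}\) and \(f=\varphi\circ s_0\). For some
\(\varepsilon>0\), all \(z\in\Sigma'\) and \(|v|<2\varepsilon\), let
\(\Phi(z,v)\in U_z\) be the point near \(s_0(z)\) with coordinates \(f(z)+v\). The
map \(\Phi\) is smooth, equivariant and holomorphic in \(v\).

\medskip
\emph{Families of spheres.}
Take a very free curve with value \(x\in U(\C)\) at zero, and precompose it with
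\(\tau\mapsto\tau^2\). Its derivative at zero now vanishes, and its pulled-back
vertical tangent bundle twisted by \(\cO(-2)\) has no \(H^1\). Evaluation of the
first jet at zero, on the space of morphisms from \(\Pone\) to the fibers of
\(\cX^\circ\), is therefore smooth at this curve. A local analytic section of the
evaluation, followed by a rescaling of \(\tau\), gives a holomorphic family
\[
 \Gamma(\tau;z,u,\beta)\in X_z^\circ\quad(\tau\in\Pone),\qquad
 \varphi(\Gamma)=u+\tau\beta+O(\tau^2)\quad(\tau\to0).
\]
It is defined for \((z,u)\) near the coordinates of \(x\) and for \(\beta\) in any
prescribed ball, and its value at \(\tau=0\) is near \(x\). After decreasing
\(\varepsilon\), finitely many such families suffice along the graph of \(s_0\)
over \(\Sigma'\), for \(|u-f(z)|<2\varepsilon\).

\medskip
\emph{Replacement.}
Let \(\theta>0\) be small. The estimates in the rest of the proof are uniform in
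\(\theta\) and in the disks, with \(\rho\) fixed. On a coordinate disk
\(|\zeta|\leq\lambda\) with \(\lambda\leq\theta\), write
\(f=f_0+\alpha\zeta+\beta\bar\zeta+O(\lambda^2)\) and put
\[
 H(z,v)=\Gamma(\lambda^2/\zeta;z,f_0+\alpha\zeta+v,\beta),\qquad |v|<\varepsilon .
\]
This map is holomorphic in both variables. On the annulus
\((1-\theta)\lambda\leq|\zeta|\leq\lambda\) we have
\(\lambda^2/\zeta-\bar\zeta=O(\theta\lambda)\), so
\(E=\varphi(H)-f-v\) is \(O(\theta\lambda)\). Choose a cutoff \(\chi\) equal to one
near the inner circle and zero near the outer circle, with
\(d\chi=O(1/(\theta\lambda))\). Replace \(\Phi\) by \(H\) on the inner disk and by
\(\Phi(z,v+\chi E)\) on the annulus.

Make this replacement on finitely many disjoint disks, in conjugate pairs,
which avoid \(Z\cup\partial\Omega\) and cover \(\Sigma'\) up to area \(\theta\).
Such disks exist by Vitali's theorem on the quotient. Denote the resulting
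equivariant family by \(\Phi_\theta\). The section \(\Phi_\theta(z,v(z))\) is
holomorphic whenever \(\dbar v+A_\theta(z,v)=0\), where \(A_\theta\) is zero on the
inner disks, is \(\dbar f\) outside the disks, and is
\[
 (1+\chi\,\partial_vE)^{-1}\bigl((1-\chi)\dbar f+E\,\dbar\chi\bigr)
\]
on the annuli. By Cauchy's estimates, \(A_\theta\) and \(\partial_vA_\theta\) are
uniformly bounded for \(|v|\leq\varepsilon/2\). They vanish outside a set of area
\(O(\theta)\).

\medskip
\emph{Correction.}
Fix a bounded right inverse \(P\colon L^4\to W^{1,4}\subset C^0\) of \(\dbar\) on
the bordered surface \(\Sigma'\), and average it under conjugation. On continuous
equivariant maps with \(|v|\leq\varepsilon/2\), the operator
\(v\mapsto-PA_\theta(\cdot,v)\) has size and Lipschitz constant
\(O(\theta^{1/4})\). Its fixed point gives an equivariant holomorphic section
\(s\) of \(\cX^\circ\) on the interior of \(\Sigma'\). On \(Z\cup\partial\Omega\) this
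section is within \(O(\theta^{1/4})\) of \(s_0\). Take \(\theta\) small.
\end{proof}

\begin{lemma}\label{lem:lift}
There are a real element \(y_0\in\cH\) with values in \(V\) and a finite set
\(\mathfrak a\) of zeros of \(h(y_0)\) such that \(\|y_0\|\leq2e\),
\(y_0(\mathfrak a)\subset V^\circ\), the function \(h(y_0)\) has no zero on \(Z\),
and
\[
 -\sum_{z\in Z}\log|h(y_0(z))|-\sum_{a\in\mathfrak a}G(a)\leq c\log\rho .
\]
\end{lemma}

\begin{proof}
Line bundles on open Riemann surfaces are trivial, so \(s\) has a holomorphic
lift \(\widetilde s\) to \(V^\circ\) near \(\overline\Omega\). The elements of
\(\cH\) that are pointwise multiples of \(\widetilde s\) form a closed subspace,
stable under \(q\) and under conjugation. Apply Lemma~\ref{lem:lax} to it with
\(v_j=b_j\widetilde s\), and write \(\Theta_j=t_j\widetilde s\). The \(t_j\) have
no common zero, since \(\widetilde s\) belongs to the subspace. On the circle,
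\(|\det\Pi(w)|\leq\rho^c\prod_{q(z)=w}|\widetilde s(z)|\). The identity
\(\mathbf b(0)=(t_j(z))_{z\in Z}\,\Pi(0)\) and subharmonicity give
\[
 \log\bigl|\det(t_j(z))_{z\in Z}\bigr|
 \geq-\int\log|\widetilde s|\,d\mu-c\log\rho .
\]

Let \(y_0=t\widetilde s\) be a linear combination of the real and imaginary parts
of the \(\Theta_j\), with coefficients chosen independently and uniformly in
\([-1,1]\). For each \(z\in Z\), the inequality \(|t(z)|<\max_j|t_j(z)|/(4e)\) has
probability at most \(1/(2e)\). Almost surely \(t\) is nonzero on the set
\(\mathfrak a\) of zeros of \(h(\widetilde s)\) in \(\Omega\). Fix a choice for
which \(t\) is nonzero on \(\mathfrak a\) and none of these \(e\) inequalities
holds. Hadamard's inequality yields
\[
 \sum_{z\in Z}\log|t(z)|\geq-\int\log|\widetilde s|\,d\mu-c\log\rho .
\]
Since \(h(y_0)=t^\ell h(\widetilde s)\), the assertion follows from the equality
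case of \eqref{eq:jensen} for \(\widetilde s\) and from \eqref{eq:proximity}.
\end{proof}

\section{The extremal section}\label{sec:extremal}

We first construct potentials on the fibers over \(Z\). This is where we use the
terminal singularities and the positive weight of \(\varpi\).

\begin{lemma}\label{lem:potential}
For each \(z\in Z\) there is a continuous function \(\psi_z\geq0\) on \(V_z\),
smooth on \(V_z^\circ\) with positive definite Levi form \(L_z\), such that
\(\psi_{\sigma z}(\bar x)=\psi_z(x)\), \(\psi_z(x)\leq C(1+|x|)\), and
\begin{equation}\label{eq:levi}
 \det\bigl(L_z(\xi_i(x),\xi_j(x))\bigr)_{i,j\leq m}
 \geq C^{-1}|x|^{-1/r}|h(x)|^{2/r}
 \qquad(x\in V_z^\circ,\ |x|\leq1).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat one point in each conjugate pair. Let \(\pi\colon Y\to X_z\)
be a resolution by blowups with centers over the singular locus. There are an
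effective exceptional divisor \(E\) and an integer \(k>0\) such that
\(\pi^*\cO(k)(-E)\) is very ample. A basis \((s_i)\) of its sections defines a
K\"ahler form \(\omega_Y\). By normality, the \(s_i\) are also functions on \(V_z\),
homogeneous of degree \(k\). The function \(\lambda=|x|^{-2k}\sum_i|s_i|^2\) is
locally on \(Y\) a positive smooth function times the squared modulus of an
equation of \(E\). Put
\[
 \psi_z=\Bigl(\sum_i|s_i|^2\Bigr)^\kappa=|x|^{2k\kappa}\lambda^\kappa ,
\]
where \(\kappa>0\) will be chosen below.

Over an open subset of \(X_z\), trivialize the punctured cone with fiber
coordinate \(t\). Over the smooth locus \(\sum_i|s_i|^2=|t|^{2k}e^u\), where \(u\)
is a potential of \(\omega_Y\). The Levi form is
\[
 \psi_z\bigl(\kappa\,\partial\dbar u+\kappa^2|k\,dt/t+\partial u|^2\bigr).
\]
It is positive definite, and its volume form is a constant times
\(\psi_z^m\,\omega_Y^n\,|dt/t|^2\). Since \(\varpi\) has weight one, it equals
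\(t\,\varpi_0\otimes(dt/t)^{\otimes r}\) for a local generator \(\varpi_0\) of
\(\cO(rK_{X_z})\). By terminality, \(\pi^*\varpi_0\) is holomorphic and vanishes
along every component of \(E\). Hence
\(|\varpi_0|^{2/r}\leq C\lambda^\alpha\omega_Y^n\) for some \(\alpha>0\), on the
members of a finite cover of \(X_z\). The ratio of the Levi volume form to
\(|\varpi|^{2/r}\) is thus at least
\[
 C^{-1}|x|^{2mk\kappa-2/r}\lambda^{m\kappa-\alpha}.
\]
Choose \(\kappa\) with \(m\kappa\leq\alpha\) and \(2mk\kappa\leq1/r\). Evaluation
on \(\xi_1\wedge\cdots\wedge\xi_m\) gives \eqref{eq:levi}, and \(2k\kappa\leq1\)
gives the upper bound for \(\psi_z\).
\end{proof}

Let \(\cK\) be the set of real \(y\in\cH\) with values in \(V\) and
\(\|y\|\leq\rho\). It is weakly compact, because weak convergence in \(\cH\)
implies locally uniform convergence. Write \(|g|=\max_k|g_k|\). With \(y_0\) and
\(\mathfrak a\) as in Lemma~\ref{lem:lift}, choose first \(\delta>0\) and then
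\(0<\eta<1\) so small that \(G\geq\delta\) on \(\mathfrak a\) and
\begin{gather}
 \sum_{a\in\mathfrak a}\bigl(2\delta+\eta G(a)-\eta\log|g(y_0(a))|\bigr)\leq1,
 \label{eq:small}\\
 \eta\log|g(y(a))|\leq\delta/2
 \quad\text{if }y\in\cK\text{ and }G(a)\geq\delta .\label{eq:cutoff}
\end{gather}
These two numbers may depend on \(\rho\). None of the constants below depends on
them. For \(y\in\cK\) such that \(h(y)\) has no zero on \(Z\), define
\begin{align*}
 W(y)&=\sum_{\substack{h(y(a))=0\\ G(a)\geq\delta}}
 \max\bigl\{0,\ (1-\eta)G(a)+\eta\log|g(y(a))|-2\delta\bigr\},\\
 M(y)&=-\sum_{z\in Z}\log|h(y(z))|-W(y),\\
 \cF(y)&=\|y\|^2-\sum_{z\in Z}\psi_z(y(z))+M(y).
\end{align*}
Set \(\cF=+\infty\) on the rest of \(\cK\). Call a zero \(a\) \emph{rewarded} if its
term in \(W(y)\) is positive. By \eqref{eq:cutoff}, each term is at most
\((1-\eta)G(a)\), and a rewarded zero has \(G(a)>3\delta/2\). It also has
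\(g(y(a))\neq0\), so \(y(a)\in V^\circ\).

\begin{lemma}\label{lem:minimizer}
The functional \(\cF\) has a minimizer \(y\in\cK\). It satisfies \(\|y\|<\rho\) and
\begin{equation}\label{eq:loss}
 -\sum_{z\in Z}\log|h(y(z))|-\sum_{a\ \mathrm{rewarded}}G(a)\leq c\log\rho .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:lift} and \eqref{eq:small} give \(\cF(y_0)\leq c\log\rho\). For any
\(y\in\cK\) with \(\cF(y)\) finite, \eqref{eq:jensen} gives
\[
 M(y)\geq-\eta\sum_{z\in Z}\log|h(y(z))|-(1-\eta)\int\log|h(y)|\,d\mu
 \geq-c\log\rho .
\]
Also \(\cF(y)\geq\frac12\|y\|^2-C+M(y)\), by the upper bound for \(\psi_z\). Along a
minimizing sequence, the values \(|h(y(z))|\) for \(z\in Z\) therefore stay away
from zero. Pass to a weak limit. The terms of \(W\) vanish near the level
\(G=\delta\), so \(W\) converges by Hurwitz's theorem. The terms at \(Z\) converge and
the norm is lower semicontinuous. Thus the limit \(y\) is a minimizer.

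We obtain \(\frac12\|y\|^2+M(y)\leq c\log\rho\). Hence \(\|y\|<\rho\) and
\(M(y)\leq c\log\rho\). The left side of \eqref{eq:loss} is at most \(M(y)\).
\end{proof}

Fix this minimizer. An \emph{admissible field} is a map
\(v=\sum_jf_j\xi_j(y)\), where the \(f_j\) are holomorphic on \(\Omega\) and
\(|f_j|(1+|y|)^d\) is bounded. Admissible fields are bounded. Their closure
\(\cM\subset\cH\) is stable under multiplication by \(q\) and under conjugation.

\begin{lemma}\label{lem:variation}
Every \(v\in\cM\) satisfies
\begin{equation}\label{eq:variation}
 \sum_{z\in Z}L_z(v(z),v(z))\leq\rho^c\|v\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous Hermitian forms, invariant under conjugation. Each
takes on \(v\) the sum of its values on the real and imaginary parts. We may
therefore assume that \(v\) is admissible with equivariant coefficients \(f_j\).

\medskip
\emph{The variations.}
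For \(z\in\Omega\), the vector field \(\sum_jf_j(z)\xi_j(z,\cdot)\) is bounded on
the unit ball about \(y(z)\), uniformly in \(z\). Its flow \(\Phi(z,\tau)\) from
\(y(z)\) is thus defined for complex \(\tau\) in a disk independent of \(z\). It is
holomorphic in \((z,\tau)\), is equivariant, takes values in \(V_z\), and satisfies
\(|\Phi-y|\leq1\). For small real \(t\) and \(0\leq i\leq p\), put
\[
 y_{i,t}(z)=\Phi(z,t\gamma_i(z))
 =y(z)+t\gamma_i(z)v(z)+t^2\gamma_i(z)^2v_2(z)+O(t^3).
\]
Here \(v_2\) does not depend on \(i\), and the expansion is uniform on \(\Omega\).
Since \(\|y\|<\rho\), these maps belong to \(\cK\). We compute the sum over \(i\) of
the coefficients of \(t^2\) in each term of \(\cF(y_{i,t})\), using
\(\sum_i\gamma_i^2=0\).

\medskip
\emph{The norm and the terms at \(Z\).}
The coefficient in \(\|y_{i,t}\|^2\) is
\(\|\gamma_iv\|^2+2\operatorname{Re}\langle y,\gamma_i^2v_2\rangle\), and the sum is
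\(\sum_i\|\gamma_iv\|^2\). The coefficient in \(\psi_z(y_{i,t}(z))\) is
\(|\gamma_i(z)|^2L_z(v(z),v(z))+\operatorname{Re}(a_z\gamma_i(z)^2)\), with \(a_z\)
independent of \(i\). As \(\gamma_0=1\), the sum is at least \(L_z(v(z),v(z))\). The
same calculation gives zero for the pluriharmonic function \(\log|h|\).

\medskip
\emph{The rewarded zeros.}
For each rewarded zero \(a\), choose \(k\) with \(|g_k(y(a))|=|g(y(a))|\). Choose
disjoint closed coordinate disks \(\Delta_a\subset\{G>\delta\}\) about these points,
on which \(q\) and \(g_k(y)\) do not vanish and \(h(y)\) has no other zero. For small
\(\tau\), put
\[
 f(z,\tau)=h(\Phi(z,\tau)),\qquad
 \phi(z,\tau)=(1-\eta)\log\frac{\rho}{q(z)}+\eta\log g_k(\Phi(z,\tau))-2\delta ,
\]
with holomorphic branches of the logarithms on \(\Delta_a\). The zeros of
\(h(y_{i,t})\) in \(\Delta_a\) contribute to \(W(y_{i,t})\) at least the real part of
\begin{equation}\label{eq:contour}
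 \frac1{2\pi\sqrt{-1}}\oint_{\partial\Delta_a}
 \phi(z,t\gamma_i)\,
 \frac{f_z(z,t\gamma_i)+t\gamma_i'\,f_\tau(z,t\gamma_i)}{f(z,t\gamma_i)}\,dz ,
\end{equation}
by the residue theorem. All other zeros contribute nonnegatively. The sum of these
real parts over \(a\) is therefore a smooth lower bound for \(W(y_{i,t})\), with
equality at \(t=0\).

The integrand has the form \(A(z,t\gamma_i)+t\gamma_i'B(z,t\gamma_i)\), where \(A\)
and \(B\) are holomorphic near \(\partial\Delta_a\times\{0\}\) and independent of
\(i\). Its coefficient of \(t^2\) is
\[
 \tfrac12A_{\tau\tau}(z,0)\gamma_i^2+B_\tau(z,0)\gamma_i\gamma_i' .
\]
The sum over \(i\) vanishes, since differentiating \(\sum_i\gamma_i^2=0\) gives
\(\sum_i\gamma_i\gamma_i'=0\).

Substituting this lower bound for \(W\) produces, for each \(i\), a smooth upper
bound for \(\cF(y_{i,t})\) that equals \(\cF(y)\) at \(t=0\). It has a local minimum
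there, so its coefficient of \(t^2\) is nonnegative. Summing over \(i\) gives
\(\sum_{z\in Z}L_z(v(z),v(z))\leq\sum_i\|\gamma_iv\|^2\), which implies
\eqref{eq:variation}.
\end{proof}

\begin{proposition}\label{prop:growth}
The minimizer satisfies \(\max_{z\in Z}|y(z)|\geq\rho^{-c}\).
\end{proposition}

\begin{proof}
We may assume that \(|y|\leq1\) on \(Z\). Let \(\nu\) be the outer function on the
disk with boundary modulus \((1+|\widehat y|)^{-d}\). The function
\(\log(1+|\widehat y|)\) is bounded above by the Poisson integral of its boundary
values. Hence \(|\nu|(1+|\widehat y|)^d\leq1\) on the disk. Concavity of the
logarithm gives \(|\nu(0)|\geq(1+\|y\|)^{-d}\geq\rho^{-c}\). All the fields
\(\nu(q)b_j\xi_i(y)\) are admissible. Put
\[
 v_{ij}=\nu(q)b_j\xi_i(y),\qquad 1\leq i\leq m,\quad1\leq j\leq e .
\]
If \(q\) is unramified over \(w\) and \(h(y)\) has no zero on \(q^{-1}(w)\), their values
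form a basis of \(\bigoplus_{q(z)=w}T_{y(z)}V_z\). This space contains the values of
\(\cM\), so Lemma~\ref{lem:lax} applies. Write \((v_{ij})=\Theta\Pi\). On the circle
the \(\widehat v_{ij}\) have norm at most \(\rho^c\), and hence
\(|\det\Pi|\leq\rho^c\) there.

\medskip
\emph{Zeros of the determinant.}
Fix \(w\) in the disk, and let \(\cO\) be the ring of holomorphic germs at \(w\). For
\(a\in q^{-1}(w)\), let \(\cE_a\) be the module of germs at \(a\) spanned by all the
\(\xi_j(y)\), and let \(\cE'_a\) be the submodule spanned by the first \(m\). The
function \(\nu\) has no zeros, and the \(b_j\) are a basis of
\(\bigoplus_a\cO_{\Sigma,a}\) over \(\cO\). Thus the \(v_{ij}\) are an \(\cO\)-basis of
\(\bigoplus_a\cE'_a\), and the free module spanned by \(\Theta\) contains
\(\bigoplus_a\cE_a\). It follows that
\[
 \ord_w\det\Pi\geq\sum_{q(a)=w}\dim_\C\cE_a/\cE'_a .
\]
At a rewarded zero, \(\cE_a\) is the pullback of \(T_{V^\circ/\cA}\). Condition~(c)
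then gives \(\dim\cE_a/\cE'_a=\frac1r\ord_ah(y)\). By Jensen's inequality,
\begin{equation}\label{eq:det}
 \log|\det\Pi(0)|\leq c\log\rho-\frac1r\sum_{a\ \mathrm{rewarded}}G(a).
\end{equation}

\medskip
\emph{Comparison at \(Z\).}
Let \(J\) be the Gram determinant of the \(v_{ij}\) for the form on the left of
\eqref{eq:variation}. The family \(\Theta\) is orthonormal, so its Gram determinant
for this form is at most \(\rho^c\). Thus \(J\leq\rho^c|\det\Pi(0)|^2\). On the other
hand, \eqref{eq:levi} gives
\begin{align*}
 J&=|\nu(0)|^{2me}\,|\det\mathbf b(0)|^{2m}
 \prod_{z\in Z}\det\bigl(L_z(\xi_i(y(z)),\xi_j(y(z)))\bigr)_{i,j\leq m}\\
 &\geq\rho^{-c}\prod_{z\in Z}|y(z)|^{-1/r}|h(y(z))|^{2/r}.
\end{align*}
Combining the two bounds with \eqref{eq:det}, we find
\[
 -\sum_{z\in Z}\log|y(z)|\leq c\log\rho
 +2\Bigl(-\sum_{z\in Z}\log|h(y(z))|-\sum_{a\ \mathrm{rewarded}}G(a)\Bigr).
\]
By \eqref{eq:loss}, the right side is at most \(c\log\rho\).
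\end{proof}

\section{Polynomial limits and the proof of Theorem~\ref{thm:main}}\label{sec:limit}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
For each large \(\rho\), expand the coefficient vector of the minimizer as
\(\sum_ku_kw^k\), with \(u_k\in\R^{Ne}\). Proposition~\ref{prop:growth} and
\(\|y\|<\rho\) give \(u_0\neq0\) and \(\|y\|\leq\rho^D|u_0|\), for an integer \(D\)
depending only on \(d\). Hence \(|u_k|\leq\rho^{D-k}|u_0|\). Multiply \(y\) by a real
constant so that \(\max_{k\leq D}|u_k|=1\). As \(\rho\to\infty\), the terms with
\(k>D\) tend to zero uniformly on compact sets. Along a subsequence, the remaining
terms converge to a nonzero real polynomial vector of degree at most \(D\). The
corresponding element of \(\cA^N\) takes values in \(V\) at every point of \(\Sigma\).
It belongs to \(V(\cA)\) because \(\cA\) is reduced.
\end{proof}

We use two results from birational geometry.
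\begin{enumerate}
\item[(i)] If every terminal Fano variety over a field \(k\) of characteristic zero
has a \(k\)-point, then so does every smooth proper geometrically rationally
connected \(k\)-variety \cite[Theorem~1.3]{Pieropan}. This rests on the minimal
model program and on \cite{HX}.
\item[(ii)] The smooth locus of a positive-dimensional complex klt Fano variety
contains a very free rational curve \cite[Theorem~1.1 and Corollary~1.2]{Xu},
\cite[Corollary~6.2]{CT}. By the Lefschetz principle, the same holds over every
algebraically closed field of characteristic zero.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The given variety descends to a nonreal subfield of transcendence degree one that is
finitely generated over \(R\). We may therefore assume that \(F\) is the function
field of a smooth projective connected curve \(B\) over \(R\). By~(i), it suffices to
find an \(F\)-point on a terminal Fano variety \(X\) of dimension \(n\geq1\) over \(F\).

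\medskip
\emph{The data over \(F\).}
Choose \(r\) such that \(-rK_X\) defines a projectively normal embedding, with cone
\(V=\Spec S\). The punctured cone \(V^\circ\) over the smooth locus \(X^\circ\) is the
complement of the zero section in the total space of
\(\omega_{X^\circ}^{\otimes r}\). If \(\varpi_0\) is a local generator of this bundle
and \(t\) is the associated fiber coordinate, the forms
\(t\,\varpi_0\otimes(dt/t)^{\otimes r}\) glue to the required form \(\varpi\). Let \(g\)
generate the ideal of \(V\setminus V^\circ\).

Choose homogeneous generators of the \(S\)-module of \(F\)-derivations of \(S\), and
lift them to polynomial vector fields. They span the tangent bundle of \(V^\circ\).
Add to the list \(m\) generically independent homogeneous fields
\(\xi_1,\ldots,\xi_m\), with \(\xi_1\) multiplied by a nonzero homogeneous element of
the ideal of \(V\setminus V^\circ\). The function \(h\) in~(c) then extends to an
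element of \(S\), because \(V\) is normal and \(V\setminus V^\circ\) has codimension at
least two. It vanishes on \(V\setminus V^\circ\).

By~(ii) and smoothness of evaluation, a finite-type family of very free curves in
\(X^\circ\) covers a dense open set \(U\). Shrink \(U\) so that it avoids \(\{h=0\}\) and
has \'etale coordinates. Choose a smooth projective compactification of \(U\) with
simple normal crossings boundary, a closed point of \(V\setminus\{h=0\}\), and a
relation \(1+\sum_{i\geq1}\gamma_i^2=0\) in \(F\).

\medskip
\emph{Spreading out.}
These objects extend over an affine open \(B^\circ\subset B\). Shrink \(B^\circ\) so
that the algebraic conditions in (b)--(d) hold on all geometric fibers. For
terminality, spread out a log resolution of \(X\). We also require that the
compactification of \(U\) and all its boundary strata be smooth over \(B^\circ\), and
that the closed point extend to a finite flat cover of \(B^\circ\) mapping to
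\(\{h\neq0\}\). By Riemann--Roch there is a function \(q\) whose poles are exactly
\(B\setminus B^\circ\). Subtract a constant to make it unramified over zero. Then
\(\cO(B^\circ)\) is free over \(R[q]\), and we choose a basis.

All these objects descend to a finitely generated \(\mathbf Q\)-subalgebra
\(\Lambda\subset R\). After inverting an element of \(\Lambda\), their stated
properties hold over every geometric point of \(\Spec\Lambda\), by constructibility.
Each homomorphism \(\Lambda\to\R\) then gives a real Fano datum. The fiber bundle
condition in~(d) follows from Ehresmann's theorem for the compactification and its
boundary.

The \(b_j\), the \(\gamma_i\), the coefficients of \(h\) and of the \(\xi_j\), and the
pullbacks of the coordinates and of \(1/h\) to the finite cover are integral over
\(\Lambda[q]\). Their monic equations specialize to every datum. Hence one integer
\(d\) bounds the complexity of all these data.

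\medskip
\emph{Transfer.}
Let \(D\) be given by Proposition~\ref{prop:bound}. For a real closed field \(K\),
consider the assertion that every homomorphism \(\Lambda\to K\) yields a cone with a
nonzero point \(\sum_jy_j(q)b_j\), where \(y_j\in K[q]^N\) has degree at most \(D\).
This is a first-order sentence in the language of rings, and it holds for \(K=\R\).
By Tarski's principle it holds for \(K=R\). The inclusion \(\Lambda\subset R\) gives a
nonzero point of \(V(F)\), and thus a point of \(X(F)\).
\end{proof}

\section{Uniform degree bounds and curves with real points}\label{sec:uniform}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Suppose that for every \(j\) there is a parameter \(t_j\in T(\R)\) that satisfies the
hypotheses and admits no section of degree at most \(j\). Let \(R\) be the ultrapower
of \(\R\) for a nonprincipal ultrafilter on the indices, and let \(t\in T(R)\) be the
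point defined by the \(t_j\). Then \(\cB_t(R)=\varnothing\), so \(R(\cB_t)\) is nonreal
by the Artin--Lang theorem. The condition on the generic fiber is constructible on
\(T\) \cite[IV.3.11]{Kollar}, so it holds at \(t\).

Theorem~\ref{thm:main} and properness give a section over \(\cB_t\), of some degree
\(D\). Sections of degree \(D\) are parametrized by a scheme of finite type over \(T\).
Its fiber over \(t\) has an \(R\)-point. By {\L}o\'s's theorem its fiber over \(t_j\)
has a real point for infinitely many \(j\), a contradiction.
\end{proof}

Over \(\R\), the condition \(B(\R)=\varnothing\) can be weakened to the existence of a
smooth section over the real locus \cite[\S7.1]{Wu}. The following example shows
that this is not possible in Theorems~\ref{thm:main} and~\ref{thm:uniform}. It is an
instance of the familiar failure of Weierstrass approximation over non-archimedean
fields, as are the examples in \cite[\S9]{BWII}.

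\begin{proposition}\label{prop:example}
Let \(R\supset\R\) be real closed, let \(\varepsilon\in R\) be positive, and let
\(X_\varepsilon\) be the Ch\^atelet surface over \(R(z)\) with affine equation
\[
 x^2+y^2+(u^2-a)^2=\varepsilon,\qquad a=\frac{2+z^2}{1+z^2}.
\]
The affine model has a Nash section over \(\Pone(R)\) in its relative smooth locus.
If \(\varepsilon\) is infinitesimal, then \(X_\varepsilon(R(z))=\varnothing\). For
\(R=\R\), rational points exist for all \(\varepsilon\), and their least degree tends
to infinity as \(\varepsilon\to0\).
\end{proposition}

\begin{proof}
The section is \((x,y,u)=(\sqrt\varepsilon,0,\sqrt a)\). The points at infinity on the
Ch\^atelet surface would give a nontrivial zero of a sum of three squares, so every
\(R(z)\)-point is affine. The convex hull of \(\R\) in \(R\) is a valuation ring, and its
Gauss extension to \(R(z)\) has the real residue field \(\R(z)\). If \(\varepsilon\) is
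infinitesimal, the equation forces \(u^2-a\) to have positive valuation. This is
impossible, since \(a\) is not a square in \(\R(z)\).

For \(R=\R\), approximate \(\sqrt a\) uniformly on \(\Pone(\R)\) by a rational function
\(u\). Then \(\varepsilon-(u^2-a)^2\) is positive, hence a sum of two squares in
\(\R(z)\). A degree bound along a sequence \(\varepsilon\to0\) would give a solution for
an infinitesimal \(\varepsilon\) in an ultrapower.
\end{proof}

\section{Rational curves and real integral Hodge classes}\label{sec:apps}

\begin{corollary}\label{cor:conic}
Let \(X\) be a smooth proper geometrically rationally connected variety over a real
closed field \(R\), with \(X(R)=\varnothing\). Then \(X\) contains a geometrically
integral curve of geometric genus zero. For \(R=\R\), such curves exist in bounded
degree when \(X\) ranges over a projective family of finite type.
\end{corollary}

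\begin{proof}
Let \(Q\) be the conic over \(R\) without rational points. Theorem~\ref{thm:main} for
\(R(Q)\) gives a morphism \(Q\to X\). A constant morphism would define an \(R\)-point,
because \(Q\) is proper and geometrically integral. The image is therefore a
geometrically integral curve, and L\"uroth's theorem gives its genus. For the degree
bound, apply Theorem~\ref{thm:uniform} with base curve \(Q\).
\end{proof}

Koll\'ar asked for such a curve over \(\R\) \cite[Remark~20]{AK}, and Wu constructed one
there \cite[\S7.2]{Wu}. For Fano complete intersections, the degree bound also follows
from \cite{Beraldo}.

\begin{corollary}\label{cor:hodge}
Let \(X\) be a smooth proper geometrically rationally connected variety over a real
closed field \(R\), with \(X(R)=\varnothing\). Then \(X\) satisfies the real integral
Hodge conjecture for one-cycles.
\end{corollary}

\begin{proof}
Put \(\overline R=R(\sqrt{-1})\). Rational connectedness gives \(H^2(X,\cO_X)=0\) and
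\(\operatorname{Pic}(X_{\overline R})[2]=0\). Under these hypotheses, and when
\(X_{\overline R}\) satisfies the integral Hodge conjecture for one-cycles,
\cite[Theorem~3.22]{BWI} reduces the assertion to the existence of a geometrically
irreducible curve of even geometric genus. Corollary~\ref{cor:conic} supplies one.

By birational invariance \cite[Proposition~2.13]{BWI}, we may take \(X\) projective.
Hu and Wu proved that the integral second homology of a smooth projective rationally
connected complex variety is generated by classes of curves \cite[Theorem~1.1]{HW}.
Surjectivity of the cycle class map can be tested on \(\ell\)-adic \'etale cohomology
for all primes \(\ell\). It is then invariant under extension of algebraically closed
fields, so the result holds over \(\overline R\).
\end{proof}

This answers \cite[Question~9.11]{BWII}. The hypothesis \(X(R)=\varnothing\) is
necessary for non-archimedean \(R\), by \cite[Example~9.7]{BWII}.

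\section*{Origin of the method}

The problem was suggested by the discussion of degree bounds and real closed fields in
\cite[\S12.1]{Wu}. The disk replacement in Lemma~\ref{lem:start} is taken from
\cite{Gournay,DGXoka,Wu}. Beraldo \cite{Beraldo} uses a relation
\(\sum_i\gamma_i^2=0\) to cancel second derivatives at a minimum, for polynomial maps of
finite-dimensional spaces. The same cancellation underlies Lemma~\ref{lem:variation},
and its use for the integral \eqref{eq:contour} is the mechanism of Whittaker's formula
for harmonic functions \cite{Whittaker}. Du, Guo and Xie construct rational curves on
Fano manifolds by using positive Ricci curvature to decrease the area of holomorphic
disks \cite{DGXfano}. Related disk functionals appear in \cite{LSWZ}. The additions
here are the term \(W\), which controls the passage through singular points, and the
resulting bound that is uniform in the fibration.

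\section*{Generative AI disclosure}

This paper was written by an AI system. It has not been refereed.

\end{document}
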